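# Analytic leaves for $C^{1,1}$ solutions of the homogeneous Monge–Ampère equation and a nonlinear Riemann–Hilbert problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a plurisubharmonic function with locally bounded Laplacian such that $(dd^cu)^{p+1}=0$. We prove that through every point where $u$ has a second order expansion with Levi form of rank $p$ there passes a unique germ of a complex submanifold of codimension $p$ on which $u$ is pluriharmonic. The current $(dd^cu)^p$ is an integral of disjoint submanifolds of this kind. These statements are classical for $u\in C^3$, and the second is false for $u\in C^{1,\alpha}$, $\alpha<1$. On a bounded pseudoconvex domain we obtain analytic discs which reach the boundary almost everywhere. This yields discs attached to an arbitrary smooth family of centered circles over a strictly pseudoconvex boundary, with no integrability hypothesis. We also obtain Levi leaves in $C^{1,1}$ pseudoconvex hypersurfaces, and Monge–Ampère leaves for weak geodesics of Kähler metrics.

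---

Let $D\subset\mathbb C^\ell$ be a bounded strictly pseudoconvex domain with $C^\infty$ boundary, and let $M$ be a compact submanifold of $\partial D\times\mathbb C^m$. The Riemann–Hilbert problem for $M$ asks for a map, continuous on $\overline D$ and analytic in $D$, whose graph over $\partial D$ lies in $M$. For $\ell=1$, analytic graphs describe the polynomial hull $\widehat M$ under various hypotheses on the fibers [AW, Fo, Sł, Wh2]. For $\ell\ge2$, Whittlesey [Wh1] found integrability conditions under which the Frobenius theorem foliates $M$ by graphs of CR maps. Under convexity hypotheses their analytic extensions lie in the boundary of $\widehat M$. We ask what remains of this analytic structure when the integrability conditions fail.

The difficulty is already present when the fibers are circles:
$$M=\{(z,w)\in\partial D\times\mathbb C:\ |w|=e^{-\phi(z)}\},\qquad \phi\in C^\infty(\partial D).\tag1$$
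Let $u$ be the plurisubharmonic solution of $(dd^cu)^\ell=0$ with boundary values $\phi$. If $\overline D$ is polynomially convex, the part of the boundary of $\widehat M$ over $D$ is
$$N=\{(z,w)\in D\times\mathbb C:\ |w|=e^{-u(z)}\};\tag2$$
see for example [Če2]. For $\ell\geq 2$ a solution $f$ of the Riemann–Hilbert problem has no zeros, so it exists only in the exceptional case that $u=-\log|f|$ is pluriharmonic. In general one must look for graphs over complex submanifolds of $D$ on which $u$ is pluriharmonic.

If $u\in C^3$ and $dd^cu$ has constant rank, the Frobenius theorem provides such submanifolds. This is the foliation of Bedford and Kalka [BK]; its counterpart for hypersurfaces is due to Sommer and Freeman [So, Fr]. However, the solution of the Dirichlet problem is only $C^{1,1}$ in general [BT, Kr, BF], and the null spaces of $dd^cu$ then form a merely measurable field. Dujardin [Du] constructed a solution in $\mathbb C^2$, of class $C^{1,\alpha}$ for all $\alpha<1$, such that $dd^cu\neq0$ and the support of $dd^cu$ contains no analytic disc. He recorded the expectation that $dd^cu$ is laminar when $u$ has regularity $C^2$. To our knowledge both the $C^2$ and the $C^{1,1}$ cases have been open, even in $\mathbb C^2$.

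For solutions on Hartogs domains see [Kz], and for Levi flat graphs of low regularity see [Sh]. Poletsky [Po] represents $u$ as an infimum over analytic discs, which need not be attained. Černe [Če1] finds bounded discs through interior points of the hull.

We settle both cases in all dimensions and all ranks. Theorem 1 produces the leaves, with a lower bound for their size. Theorem 2 shows that $(dd^cu)^p$ is laminar, and Corollary 1 that $C^2$ solutions have Lipschitz foliations. Theorem 3 continues the leaves to the boundary, and Corollary 2 applies this to (1). Theorem 4 and Corollary 3 concern hypersurfaces and general polynomial hulls, and Corollary 4 concerns Kähler geodesics. Two examples at the end show the limits of these statements.

The leaves will be limits, as $k\to\infty$, of level sets of quotients of analytic functions which are square integrable against $e^{-ku}$. Such functions can vary on the scale $k^{-1/2}$. The main point, Lemma 3, is that the equation allows them to do so in at most $p$ directions at once.

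Several ingredients are borrowed. Berman and Berndtsson [BB] used these weighted spaces for solutions with bounded Laplacian. The use of areas of projections in Lemma 2 goes back to [ATU]. Lemma 4 is the standard construction from bounded weights with large Hessian; compare [Ca]. Laminarity was obtained by approximation with analytic curves in [BLS, dT].

We write $dd^c=i\partial\bar\partial$ and $\beta=dd^c|z|^2$. The unit disc is $\mathbb D$, and a *$j$-plane* is a complex affine subspace of dimension $j$. We shall use the following known results.

**(A)** [BT] The currents $(dd^cu)^j$ are continuous under locally uniform convergence of continuous plurisubharmonic functions. Suppose such a function satisfies $(dd^cu)^n=0$ near $\overline E$, where $E\subset \mathbb C^n$ is bounded and open. If $g$ is upper semicontinuous on $\overline E$ and plurisubharmonic in $E$, then $g-u$ attains its maximum on $\partial E$.

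**(B)** [Hö] Let $\Phi$ be plurisubharmonic on a bounded pseudoconvex open set, and let $\alpha$ be a compactly supported $\bar\partial$-closed $(0,1)$-form. If $dd^c\Phi\ge\beta$ near the support of $\alpha$, then $\alpha=\bar\partial g$ with $\int|g|^2e^{-\Phi}\le2\int|\alpha|^2e^{-\Phi}$.

**(C)** [OT] Let $\Phi$ be plurisubharmonic on a bounded pseudoconvex open set $G$, and let $H$ be a plane. Every analytic function $s$ on $H\cap G$ extends analytically to $G$ with $\int_G|s|^2e^{-\Phi}\le C\int_{H\cap G}|s|^2e^{-\Phi}$. Here $C$ depends only on the dimension and the diameter of $G$.

From now on we assume the following.
$$\left[\ \begin{array}{l}D\subset\mathbb C^\ell\text{ is open},\ 1\le p\le\ell-1,\ u\text{ is plurisubharmonic on }D,\\ \text{the Laplacian of }u\text{ is locally bounded, and }(dd^cu)^{p+1}=0.\end{array}\right.\tag3$$
Then $dd^cu$ has locally bounded coefficients, and $u\in W^{2,q}_{loc}$ for all finite $q$. Thus $u$ is $C^1$, it has a second order Taylor expansion almost everywhere, and the powers of $dd^cu$ can be computed pointwise.

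We call $x$ a *point of rank $p$* if $u(x+h)$ is a quadratic polynomial in $h,\bar h$ up to $o(|h|^2)$, and the Hermitian part of this polynomial has rank $p$. This Hermitian part, the Levi form, is positive semidefinite. An analytic map $\gamma:\mathbb D\to D$ is a *harmonic disc* if $u\circ\gamma$ is harmonic.

The restriction of $u$ to any $(p+1)$-plane again satisfies (3). Indeed, the equation holds on almost every translate of the plane by Fubini's theorem, and hence on every translate by (A). So the maximum principle in (A) is available on each $(p+1)$-plane.

Below, $G'\Subset G\Subset D$ are open sets and $dd^cu\le\Lambda\beta$ on $G$. For real $k\ge1$ and an analytic function, vector or form $s$, put
$$|s|_k=|s|e^{-ku/2},\qquad \|s\|_{k,G}^2=k^p\int_G|s|_k^2\,dV .$$
Positive constants $C,c$ may depend on $\ell$, $\Lambda$, the diameter of $G$, the distance from $G'$ to $\partial G$, and the parameter $\delta$ when it is present. *They never depend on $k$.*

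**Lemma 1.** *If $B(y,2\tau)\subset G$ and $k\tau^2\le1$, there is an analytic function $P$ on $B(y,\tau)$ such that $v=ku-2\operatorname{Re}P$ satisfies $v(y)=0$ and $|\nabla v|\le C/\tau$.*

**Proof:** Only the bound $0\le dd^cu\le\Lambda\beta$ is used, so by mollification we may take $u$ smooth. After rescaling to $\tau=1$, the form $dd^c(ku)$ is bounded. The Poincaré formula gives a bounded real $1$-form $a$ with $da=dd^c(ku)$. Solve $\bar\partial g=a^{0,1}$ with an $L^2$ bound. Then $2\operatorname{Im}g$ differs from $ku$ by a pluriharmonic function. It has bounded $L^2$ norm and bounded Laplacian, hence bounded gradient on the smaller ball. Subtract its value at $y$. $\square$

The usual mean value inequality would give the next lemma with $k^\ell$ in place of $k^p$ in the norm.

**Lemma 2.** *If $s$ is analytic on $G$, then $|s|_k\le C\|s\|_{k,G}$ on $G'$.*

**Proof:** We may take $s$ scalar. Put $f=|s|_k^2$, and suppose first that $\ell=p+1$. Let $B(x,2d)\subset G$, with $d\le1$ and $f(x)\ne0$. Choose $y\in\overline B(x,d)$ maximizing $(d-|y-x|)^2f(y)$, and put $r=(d-|y-x|)/2$. Then
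$$d^2f(x)\le4r^2f(y),\qquad f\le4f(y)\ \text{ on }\overline B(y,r).\tag4$$
Let $E=\{z\in B(y,r):f(z)>f(y)/e\}$, and let $E_j$ be its projection to the $z_j$-axis.

We claim that some $E_j$ has area $|E_j|\ge cr^2$. The potential $v_j(\zeta)=\frac2\pi\int_{E_j}\log|\zeta-\omega|\,dA(\omega)$ has Laplacian $4$ on $E_j$, and $|\nabla v_j|\le C|E_j|^{1/2}$ everywhere. Hence
$$h(z)=\sum_j\bigl(v_j(z_j)-v_j(y_j)\bigr)-|z-y|^2$$
is pluriharmonic on $E$. If the claim fails for a small $c$, the sum has modulus at most $r^2/4$ on $\overline B(y,r)$.

Consider $\log(f/f(y))+2h/r^2$, which vanishes at $y$. At a point of $\partial E$ either $f=f(y)/e$, and this function is at most $-1/2$, or $|z-y|=r$, and it is at most $\log4-3/2<0$. This contradicts (A) and proves the claim.

Put $\tau=dk^{-1/2}$. For $a\in E$ the function $f(z)e^{k\Lambda|z-a|^2}$ is plurisubharmonic. Its mean value inequality on $B(a,\tau)$ gives
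$$f(y)\le C\tau^{-2\ell}\int_{G\cap\{|z_j-a_j|<\tau\}}f\,dV .$$
Integrating over $a_j\in E_j$, we get $r^2f(y)\le C\tau^{2-2\ell}\int_Gf\,dV$. With (4), this proves the lemma when $\ell=p+1$.

In general let $B(x,4d)\subset G$, and let $H$ be a $(p+1)$-plane through $x$. By (A) and the case just proved,
$$f(x)\le\max_{H\cap\partial B(x,2d)}f\le Ck^p\int_{H\cap\{d<|z-x|<3d\}}f .$$
Average over all such $H$ with respect to the unitarily invariant measure. $\square$

Suppose $\|s\|_{k,G}\le1$. On the ball of radius $ck^{-1/2}$ about any point of $G'$, Lemmas 1 and 2 and the Cauchy estimates allow us to write
$$s=e^P\tilde s,\quad ku=2\operatorname{Re}P+v,\quad |v|\le C,\quad|\nabla v|\le Ck^{1/2},\quad|\nabla^j\tilde s|\le Ck^{j/2}\ \ (j\le2).\tag5$$
We associate to $s$ the functions
$$\psi_s=\log(1+|s|_k^2),\qquad \varphi_s=ku+\psi_s=\log(e^{ku}+|s|^2).$$
The second is plurisubharmonic. On $G'$ we have
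$$\frac{|s|_k^2}{1+|s|_k^2}\,dd^c\log|s|^2\le dd^c\varphi_s\le Ck\beta .\tag6$$
The first inequality, valid where $s\neq0$, follows from the convexity of $\log(e^a+e^b)$. For the same reason it holds on every plane. The second follows from (5), since $\varphi_s=2\operatorname{Re}P+\log(e^v+|\tilde s|^2)$.

The *Wronskian* of $s=(s_0,\dots,s_j)$ is the analytic $j$-form
$$W(s)=\sum_{i=0}^j(-1)^is_i\,ds_0\wedge\dots\wedge\widehat{ds_i}\wedge\dots\wedge ds_j=s_0^{j+1}\,d\frac{s_1}{s_0}\wedge\dots\wedge d\frac{s_j}{s_0}.$$

**Lemma 3.** *Let $s=(s_0,\dots,s_j)$ and $\|s\|_{k,G}\le1$. Then on $G'$,*
$$|W(s)|_{(p+1)k}\le Ck^{p/2}|s|_k\qquad\text{if }j=p,\tag7$$
$$|W(s)|_{(p+2)k}\le Ck^{p/2}\qquad\text{if }j=p+1.\tag8$$

**Proof:** Since $W(s)=e^{(j+1)P}W(\tilde s)$, (7) follows from (5).

Let $j=p+1$. The formula for the Fubini–Study volume form gives
$$(dd^c\log|s|^2)^{j}\wedge\beta^{\ell-j}=c\,|W(s)|^2|s|^{-2j-2}\,dV .$$
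Choose a cutoff function $\chi\geq 0$ with compact support in $G$ and equal to $1$ on an open set $G''\Supset G'$. On its support $|s|_k\le C$, so (6) implies
$$|W(s)|^2_{(p+2)k}\,dV\le C(dd^c\varphi_s)^{p+1}\wedge\beta^{\ell-p-1}.$$
We subtract $(k\,dd^cu)^{p+1}=0$, integrate by parts, and use (6) again:
$$\begin{aligned}\int\chi\,(dd^c\varphi_s)^{p+1}\wedge\beta^{\ell-p-1}&=\sum_{i=0}^p\int\psi_s\,dd^c\chi\wedge(dd^c\varphi_s)^i\wedge(k\,dd^cu)^{p-i}\wedge\beta^{\ell-p-1}\\&\le Ck^p\int_G|s|_k^2\,dV\le C.\end{aligned}$$
Thus $\|W(s)\|^2_{(p+2)k,G''}\le Ck^p$. Since $W(s)$ is analytic, Lemma 2 gives (8). $\square$

We now split the coordinates as $z=(z',z'')\in\mathbb C^{\ell-p}\times\mathbb C^p$.

**Lemma 4.** *Let $G$ be pseudoconvex, $0<\delta<1$ and $B(y,2\delta)\subset G$. On $H=\{z'=y'\}$ use the coordinate $\eta=k^{1/2}(z''-y'')$. Suppose that $\psi$ is continuous on $H\cap G$, that $0\le\psi\le1/\delta$, and that $ku+\psi$ is plurisubharmonic there, with*
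$$dd^c(ku+\psi)\ge\delta\,dd^c|\eta|^2\qquad\text{for }|\eta|<\delta .$$
*There are constants $m_0\geq1$ and $C$ with the following property. For each $m\ge m_0$ there exist analytic functions $\sigma_0,\dots,\sigma_p$ on $G$ with*
$$\|\sigma_i\|^2_{mk,G}\le Cm^{p+4},\qquad|\sigma_0(y)|_{mk}=1,\qquad \sigma_i/\sigma_0=\eta_i+O(|\eta|^2)\ \text{ on }H\quad(i\ge1).$$

**Proof:** Choose a function $\theta(\eta)\le0$ which is supported in $|\eta|<\delta$, is smooth away from $0$, and equals $(p+1)\log|\eta|^2$ for $|\eta|<\delta/2$. If $m_0$ is large, the weight
$$\Phi=m_0(ku+\psi)+(m-m_0)ku+\theta$$
is plurisubharmonic on $H\cap G$, and $dd^c\Phi\ge dd^c|\eta|^2$ for $|\eta|<\delta$.

Take $P$ from Lemma 1 with $\tau=\delta k^{-1/2}$. Let $\chi$ be a cutoff function, equal to $1$ near $0$ and supported in the ball of radius $1/2$. Write $\eta_0=1$ and set
$$F_i=\chi(m\eta/\delta)\,\eta_i\,e^{mP}.$$
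On the support of $F_i$ we have $m|v|\le C$. On the support of $\bar\partial F_i$, $|\eta|$ is comparable to $1/m$. Computing in the coordinate $\eta$, we find
$$\int|\bar\partial F_i|^2e^{-\Phi}\,dV(\eta)\le Cm^2\,m^{2p+2}\,m^{-2p}=Cm^4 .$$

Solve $\bar\partial g_i=\bar\partial F_i$ by (B). The singularity of $\theta$ forces $g_i=O(|\eta|^2)$. Since $e^{-mku}\le Ce^{-\Phi}$, the analytic function $\sigma_i=F_i-g_i$ satisfies
$$\int_{H\cap G}|\sigma_i|^2_{mk}\,dV(z'')\le Cm^4k^{-p}.$$
Extend it to $G$ by (C). $\square$

For $s=(s_0,\dots,s_p)$, let $W''(s)$ be the coefficient of $dz''_1\wedge\dots\wedge dz''_p$ in $W(s)$. The condition which will produce a leaf through $x$ is
$$\|s\|_{k,G}\le1,\qquad s_1(x)=\dots=s_p(x)=0,\qquad|W''(s)(x)|_{(p+1)k}\ge\delta k^{p/2}.\tag9$$

**Lemma 5.** *Let $G$ be pseudoconvex, and let $x\in G'$ be a point of rank $p$ whose Levi form is at least $\lambda|z''|^2$ on the $z''$-space, where $\lambda>0$. There are $\delta>0$ and $k_1$ such that (9) has a solution $s$ for every $k\ge k_1$. The number $\delta$ depends only on $\ell,\Lambda,\lambda$, the diameter of $G$ and the distance from $G'$ to $\partial G$.*

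**Proof:** On $\{z'=x'\}$ write
$$ku=2\operatorname{Re}Q+L(\eta)+e_k(\eta),$$
where $Q$ is an analytic polynomial and $L$ is the Levi form. For all large $k$ we have $|e_k|<\lambda/8$ on $|\eta|\le1$. Put
$$\psi=\max\bigl(0,\ \tfrac\lambda4-\tfrac\lambda2|\eta|^2-e_k\bigr)$$
for $|\eta|\le1$, and $\psi=0$ elsewhere.

This function vanishes near $|\eta|=1$. For $|\eta|<1$ the function $ku+\psi$ is the maximum of $ku$ and $2\operatorname{Re}Q+L+\frac\lambda4-\frac\lambda2|\eta|^2$, and it equals the latter for $|\eta|\le1/2$. Thus Lemma 4 applies. Take $m=m_0$, divide $\sigma$ by the bound for its norm, and rename $m_0k$ as $k$. $\square$

**Proposition 1.** *Suppose $s$ satisfies (9) with $G=B(x,R)$, and put $\xi=(s_1/s_0,\dots,s_p/s_0)$. There are constants $r,\varepsilon,C$, depending only on $\ell,\Lambda,R,\delta$, and an open set $\mathcal T$ with $x\in\mathcal T\subset B(x,R/8)$, such that the following hold.*

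*(i) The map $(z',\xi)$ takes $\mathcal T$ biholomorphically onto $\{|z'-x'|<r,\ |\xi|<r\}$. Its inverse $z''=g(z',\xi)$ satisfies $|\partial g/\partial z'|\le C$ and $|\partial g/\partial\xi|\le Ck^{-1/2}$.*

*(ii) On $\mathcal T$ we have $1/C\le|s_0|_k\le C$ and $|d\xi|\le Ck^{1/2}$.*

*(iii) Let $\gamma$ be a harmonic disc in $B(x,R/2)$ whose center is a point of $\mathcal T$ with $|z'-x'|\le r/2$ and $|\xi|\le r/2$. Then for $|\zeta|<\varepsilon$ we have $\gamma(\zeta)\in\mathcal T$ and $|\xi(\gamma(\zeta))-\xi(\gamma(0))|\le C|\zeta|$.*

**Proof:** Put
$$J=k^{-p/2}\det(\partial\xi/\partial z'')=k^{-p/2}W''(s)/s_0^{p+1},\qquad a=|s_0(x)|_k,\qquad b=|J(x)|.$$
By Lemma 2, (7) and (9), both $a$ and $b$ lie between $c$ and $C$. Let
$$U=\{z\in B(x,R/8):\ |s_0|_k>a/2,\ |J|>b/2\}.$$
By (5), at all points within distance $ck^{-1/2}$ of $\overline U$ we have
$$|s_0|_k\ge a/4,\qquad|J|\ge b/4,\qquad|\xi|\le C,\qquad|d\xi|\le Ck^{1/2}.\tag{10}$$
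At these points all singular values of $\partial\xi/\partial z''$ are therefore comparable to $k^{1/2}$. So $(z',\xi)$ are local coordinates, and in these coordinates
$$|\partial z''/\partial\xi|\le Ck^{-1/2},\qquad|\partial z''/\partial z'|\le C.\tag{11}$$
The second inequality follows from Cramer's rule, since by (7) every $p\times p$ minor of $\partial\xi/\partial z$ is at most $Ck^{p/2}$.

Let $m$ be a positive integer and let $\sigma$ be analytic on $B(x,R/2)$. We claim that on $\overline U$,
$$\bigl|\nabla_{(z',\xi)}(\sigma/s_0^m)\bigr|\le C_m\|\sigma\|_{mk,B(x,R/2)} .\tag{12}$$
Normalize $\sigma$ to have norm $1$. For the derivatives in $\xi$, (12) follows from (5), (10) and (11).

For the derivatives in $z'$, consider the vector $(s_0^m,s_0^{m-1}s_1,\dots,s_0^{m-1}s_p,\sigma)$. By Lemma 2 its norm on $B(x,R/2)$, with weight $mk$, is at most $C_m$. Hence (8) gives
$$|d\xi_1\wedge\dots\wedge d\xi_p\wedge d(\sigma/s_0^m)|\le C_mk^{p/2}\quad\text{on }\overline U.$$
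The coefficient of $dz''_1\wedge\dots\wedge dz''_p\wedge dz'_j$ in this form is $k^{p/2}J$ times the derivative of $\sigma/s_0^m$ in $z'_j$ at fixed $\xi$. Since $|J|\ge b/2$, this proves (12).

Next consider a smooth path in $\overline U$ from $x$ to a point $y\in\partial U$, and let $L$ be the length of its image under $(z',\xi)$. We show that $L\ge c$. If $|y-x|=R/8$, this follows from (11). If $|J(y)|=b/2$, it follows from (12) with $m=p+1$ and $\sigma=k^{-p/2}W''(s)$, whose norm is bounded by (7).

In the remaining case $|s_0(y)|_k=a/2$. We apply Lemma 4 at $y$, on the domain $B(x,R/2)$, with $\psi=\psi_s$. This function is bounded by Lemma 2. The required lower bound for $dd^c\varphi_s$ on $\{z'=y'\}$ follows from (6), (10) and the bound for the singular values. We obtain $\sigma_0$ with $|\sigma_0(y)|_{mk}=1$ and norm at most $Cm^{p/2+2}$. Applying Lemma 2 at $x$, we have
$$|\sigma_0/s_0^m|(y)=2^ma^{-m},\qquad|\sigma_0/s_0^m|(x)\le Cm^{p/2+2}a^{-m},$$
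with $C$ independent of $m$. Fix an integer $m\ge m_0$ with $Cm^{p/2+2}\le2^{m-1}$. Then (12) gives $L\ge c$ in this case also.

It follows that each segment of length less than $c$ issuing from $(x',0)$ lifts under $(z',\xi)$ to a path in $U$ starting at $x$. Indeed, the lift has bounded speed by (11) and cannot reach $\partial U$. These lifts define an analytic inverse on a ball of fixed radius. This proves (i) and (ii).

For (iii), write $u\circ\gamma=2\operatorname{Re}h$ with $h$ analytic. The analytic vector $e^{-kh}\,s\circ\gamma$ is bounded by $C$ on $\mathbb D$, and its first component has modulus at least $c$ at $0$. By the Schwarz lemma, $(z',\xi)\circ\gamma$ is analytic with bounded derivative on a disc of fixed radius $\varepsilon$. After decreasing $\varepsilon$, it takes values in the range of the coordinates in (i). The identity $\gamma''=g(\gamma',\xi\circ\gamma)$ between the components of $\gamma$ holds near $0$, hence for all $|\zeta|<\varepsilon$. $\square$

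We call $\mathcal T$ the *tube* of $x$ at level $k$.

**Proposition 2.** *Suppose that (9) has solutions on $B(x,R)$, with the same $\delta$, for a sequence $k\to\infty$. Then $x$ lies on an analytic graph $\Gamma_x=\{z''=g_x(z'),\ |z'-x'|<r\}\subset\overline B(x,R/8)$ on which $u$ is pluriharmonic. Here $r$ is as in Proposition 1, and $|dg_x|\le C$. Every harmonic disc with center $x$ maps a neighborhood of $0$ into $\Gamma_x$.*

**Proof:** Let $g_k$ be the map of Proposition 1 at level $k$. A subsequence of $g_k(\cdot,0)$ converges to a map $g_x$. On the graph of $g_k(\cdot,0)$, by (ii), $u$ differs by at most $C/k$ from the pluriharmonic function $k^{-1}\log|s_0|^2$. So $u$ is pluriharmonic on the limit graph.

A harmonic disc with center $x$ may be shrunk so as to lie in $B(x,R/2)$. By (i) and (iii), its part over $|\zeta|<\varepsilon$ is then within $Ck^{-1/2}$ of the graph of $g_k(\cdot,0)$. Let $k\to\infty$. $\square$

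**Theorem 1.** *Suppose that $u$ satisfies (3) and that $x$ is a point of rank $p$. Then $x$ lies on a complex submanifold $\Gamma_x$ of codimension $p$ on which $u$ is pluriharmonic and the functions $\partial u/\partial z_j$ are analytic. The tangent space to $\Gamma_x$ at $x$ is the null space of the Levi form, and $\Gamma_x$ contains the germ of every harmonic disc with center $x$.*

*If $dd^cu\le\Lambda\beta$ on $B(x,R)\Subset D$, and the nonzero eigenvalues of the Levi form at $x$ are at least $\lambda$, then $\Gamma_x$ may be taken to be a graph over a ball in its tangent space whose radius depends only on $\ell,\Lambda,R,\lambda$.*

**Proof:** Choose unitary coordinates in which the null space is the $z'$-space, and apply Lemma 5 and Proposition 2.

If $\gamma$ is an analytic disc with center $x$ and tangent vector $X$, the mean of $u\circ\gamma-u(x)$ over $|\zeta|=t$ is $t^2L(X)+o(t^2)$, where $L$ is the Levi form. So tangents to harmonic discs are null vectors. This identifies the tangent space.

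Let $f$ be analytic on $\Gamma_x$ and let $e_j$ be a coordinate vector. For small $t>0$ the function $t^{-1}\bigl(u(z+tf(z)e_j)-u(z)\bigr)$ is plurisubharmonic on any given relatively compact part of $\Gamma_x$. Its limit as $t\to0$ is $2\operatorname{Re}(fu_{z_j})$. Replacing $f$ by $-f$ and $\pm if$, we see that $fu_{z_j}$ is pluriharmonic. The choices $f=1$ and $f=z'_1$ give $dz'_1\wedge\bar\partial u_{z_j}=0$ on $\Gamma_x$. So $u_{z_j}$ is analytic there. $\square$

**Theorem 2.** *If $u$ satisfies (3), then the current $T=(dd^cu)^p$ is laminar. That is,*
$$T=\int[\Gamma]\,d\nu(\Gamma)$$
*for a positive measure $\nu$ on a family of pairwise disjoint, locally closed complex submanifolds of codimension $p$. The function $u$ is pluriharmonic on each of them.*

**Proof:** The current $T$ has locally bounded coefficients and is carried by the points of rank $p$. At each such point the Levi form is positive definite on some coordinate $p$-plane. By Lemma 5 these points form countably many sets $Y$, on each of which we may use the same splitting $(z',z'')$ and the same $\Lambda,R,\delta,k_1$. After subdividing, we may assume that $Y$ has diameter less than $R/4$ and projects into the interior of a closed ball $Z$ in the $z'$-space. The radius $\rho$ of $Z$ may be taken as small as we please.

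Let $x,y\in Y$ and $k\ge k_1$. Apply Proposition 1(iii) to the discs in $\Gamma_y$ which lie over linear discs of radius $r/2$ centered in $Z$. If $\rho$ is small, we obtain the following.
$$\left[\ \begin{array}{l}\text{If }\Gamma_y\text{ meets the tube of }x\text{ over }Z\text{ at a point where }|\xi|\le r/4,\text{ then}\\ \text{over all of }Z\text{ it stays in the tube, and }\xi\text{ varies by at most }r/8.\end{array}\right.\tag{13}$$
In particular $\Gamma_x$ stays over $Z$ in the part $|\xi|\le r/8$ of its own tube.

Since $|d\xi|\le Ck^{1/2}$ in the tube, the hypothesis of (13) holds whenever $|g_y-g_x|\le c_1k^{-1/2}$ somewhere on $Z$, for a suitable constant $c_1$. In that case $|g_y-g_x|\le Ck^{-1/2}$ on all of $Z$. As $k\geq k_1$ is arbitrary,
$$\max_Z|g_y-g_x|\le C_Y\min_Z|g_y-g_x| .\tag{14}$$

Take the closure of the family $\{g_x:x\in Y\}$ under uniform convergence on $Z$. It still satisfies (14), so its graphs are disjoint. Index them by their values $a$ at the center of $Z$, and call them $\Gamma^a$. The values $a$ form a compact set $A\subset\mathbb C^p$. The union $K$ of the graphs is compact and contains $Y$. By (14), the map $\pi:K\to A$ which equals $a$ on $\Gamma^a$ is Lipschitz.

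The function $u$ is pluriharmonic on each $\Gamma^a$. As in Theorem 1, at almost every point of $K$ where $T\ne0$, the tangent space to the graph is the null space of $dd^cu$.

We show that $1_KT$ is closed over the interior of $Z$. For $k\ge k_1$ choose $n\le Ck^p$ points $x_1,\dots,x_n\in Y$ whose indices form a $c_1k^{-1/2}$-net of $A$. Fix a smooth function of $\xi$ with values in $[0,1]$, equal to $1$ for $|\xi|\le r/2$ and to $0$ for $|\xi|\ge3r/4$. Let $\theta_j$ be this function on the tube of $x_j$, extended by zero over $Z$.

For a $(1,0)$-form $\alpha$, diagonalizing $dd^cu$ shows that
$$|\alpha\wedge T|^2\,dV\le C\,i\alpha\wedge\bar\alpha\wedge T\wedge\beta^{\ell-p-1}.$$
On the tube, (6) gives $i\,d\xi_i\wedge d\bar\xi_i\le C\,dd^c\varphi_s$. Take a cutoff function $\chi\geq0$ in $B(x_j,R)$ which equals $1$ on $B(x_j,R/8)$. Since $dd^cu\wedge T=0$,
$$\int|d\theta_j\wedge T|^2dV\le C\int\chi\,dd^c\varphi_s\wedge T\wedge\beta^{\ell-p-1}=C\int\psi_s\,dd^c\chi\wedge T\wedge\beta^{\ell-p-1}\le Ck^{-p}.$$

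Therefore $\Theta_k=\max_j\theta_j$ satisfies $\int|d\Theta_k\wedge T|^2dV\le C$. By (13), $\Theta_k=1$ on $K$, and $\Theta_k$ vanishes outside the $Ck^{-1/2}$-neighborhood $K_k$ of $K$. So $d\Theta_k=0$ almost everywhere outside $K_k\setminus K$, a set whose volume tends to $0$. By the Cauchy–Schwarz inequality, $d(\Theta_kT)\to0$ in $L^1$. Since $\Theta_kT\to1_KT$, the latter current is closed.

Let $F$ be a Lipschitz function on $A$, and extend $F\circ\pi$ to a Lipschitz function $\tilde F$ on $\mathbb C^\ell$. It is constant on each graph, so $d\tilde F\wedge T=0$ almost everywhere on $K$. Thus $\tilde F1_KT$ is closed. Its direct image under $z'$ is a closed current of degree $0$, that is, a constant.

Write $\mu\,dV(z'')$ for the restriction of $T$ to the planes $z'=\text{const}$. Letting $F$ range over a countable dense set, we conclude that the image under $\pi$ of $1_K\,\mu(z',\cdot)\,dV(z'')$ is the same measure $\nu_K$ on $A$ for almost every $z'\in Z$.

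Let $\omega$ be a test form of degree $2(\ell-p)$, and write its restriction to the graphs as $\omega_0\,dV(z')$. Since $T\wedge\omega$ depends only on the restriction of $\omega$ to the null space, it equals $\omega_0\mu\,dV$ almost everywhere on $K$. Fubini's theorem now gives
$$1_KT=\int_A[\Gamma^a]\,d\nu_K(a).$$

Finally, list the compact sets $K$ obtained from all the sets $Y$ as $K^1,K^2,\dots$. They carry $T$. From each graph of $K^j$ remove its boundary and its intersection with $K^1\cup\dots\cup K^{j-1}$. The remaining submanifolds are disjoint, and summing over $j$ proves the theorem. $\square$

**Note:** By the example of [Du], Theorem 2 is false if boundedness of the Laplacian is replaced by $u\in C^{1,\alpha}$ for all $\alpha<1$.

**Corollary 1.** *If $u$ is a $C^2$ plurisubharmonic function whose Levi form has constant rank, then its null spaces are tangent to a Lipschitz foliation by complex submanifolds.*

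**Proof:** We may assume that the rank $p$ satisfies $1\le p\le\ell-1$. The remainder in Taylor's formula is locally uniform, so $k_1$ in Lemma 5 is too. In the last proof we may therefore take $Y$ to be a neighborhood of any given point. By (14), $(z',\pi)$ is a bi-Lipschitz foliation chart there. $\square$

The next theorem says that the leaves do not end inside the domain, except on a set of harmonic measure zero.

**Theorem 3.** *Suppose that $u$ satisfies (3), that $D$ is bounded and pseudoconvex, and that $x$ is a point of rank $p$. Then there is an immersed harmonic disc $\gamma:\mathbb D\to D$ with $\gamma(0)=x$ whose radial limits lie in $\partial D$ almost everywhere.*

**Proof:** By restricting to a $(p+1)$-plane on which the Levi form at $x$ has rank $p$, we may assume that $\ell=p+1$.

Consider all germs of smooth complex curves in $D$ on which $u$ is harmonic, with the sheaf topology. This space is Hausdorff by the identity theorem. The component $S$ containing the germ of $\Gamma_x$ at $x$ is a Riemann surface immersed in $D$. Since $D$ is bounded, the universal cover of $S$ is $\mathbb D$. This gives an immersed harmonic disc $\gamma$ with center $x$. We write $\dot\gamma$ for its derivative.

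Suppose that the nontangential limits of $\gamma$ lie in $D$ on a set of positive measure. For $e^{i\theta}$ in that set, let $V_\theta$ be the convex hull of $e^{i\theta}$ and $\{|\zeta|\le1/2\}$. Then $\gamma(V_\theta\cap\mathbb D)\Subset D$. Also $(1-|\zeta|)|\dot\gamma(\zeta)|\to0$ as $\zeta\to e^{i\theta}$ in $V_\theta$, by the Cauchy estimates in a wider angle.

By Egorov's theorem we can choose a compact subset $E$ of positive measure on which both statements are uniform. Let $\Pi$ be the union of the interiors of the $V_\theta$ for $e^{i\theta}\in E$. Then $\gamma(\overline\Pi\cap\mathbb D)$ lies in a compact set $K\subset D$, and
$$(1-|\zeta|)|\dot\gamma(\zeta)|\to0\quad\text{as }|\zeta|\to1\text{ in }\overline\Pi\cap\mathbb D.\tag{15}$$
The domain $\Pi$ is bounded by a rectifiable Jordan curve. So $E$ has positive harmonic measure in $\Pi$, by the theorem of F. and M. Riesz.

Choose a pseudoconvex $G\Subset D$ containing $K$. Lemma 5 gives solutions $s^k$ of (9) on $G$ for all large $k$. Put
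$$f_k=k^{-p/2}|W(s^k)|_{(p+1)k}\circ\gamma .$$
Because $u\circ\gamma$ is harmonic, $f_k$ is the modulus of an analytic vector function. By (7) and Lemma 2 these functions are uniformly bounded near $\overline\Pi\cap\mathbb D$, and $f_k(0)\ge\delta$.

Let $1/2<t<1$. In $\Pi\cap\{|\zeta|<t\}$, the part of the boundary on $|\zeta|=t$ has harmonic measure at $0$ at least that of $E$ in $\Pi$. By the two constants theorem, $f_k\ge2\delta_1$ at some point of $\overline\Pi\cap\{|\zeta|=t\}$, where $\delta_1>0$ is independent of $k$ and $t$. By equicontinuity there is one point $\zeta_t$ in this set with $f_k(\zeta_t)\ge\delta_1$ for a sequence $k\to\infty$.

Multiply each $s^k$ by a suitable unitary matrix, pass to a subsequence, and permute the coordinates. Then (9) holds at $y=\gamma(\zeta_t)$, on a ball and with a constant that are independent of $t$. By Proposition 2, $y$ lies on a graph $\Gamma_y$ over a disc of radius $r$ independent of $t$. Moreover $u$ is harmonic on $\Gamma_y$, and $\Gamma_y$ contains the germ of $\gamma$ at $\zeta_t$.

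This graph defines a map of the disc of radius $r$ into $S$. It lifts to a map into $\mathbb D$ sending the center to $\zeta_t$. The Schwarz–Pick lemma gives $(1-t^2)|\dot\gamma(\zeta_t)|\ge r$, which contradicts (15). $\square$

We return to the Riemann–Hilbert problem.

**Corollary 2.** *Let $D\subset\mathbb C^\ell$, $\ell\ge2$, be bounded and strictly pseudoconvex with $C^\infty$ boundary. Let $M,u,N$ be as in (1) and (2). Suppose that $u$ is not pluriharmonic, and let $p$ be the largest integer with $(dd^cu)^p\ne0$.*

*Then for $(dd^cu)^p$-almost every $x\in D$, each point of $N$ over $x$ lies on a complex submanifold of $N$ of dimension $\ell-p$. Each such point is also the center of a bounded analytic disc $(\gamma,f):\mathbb D\to N$ whose radial limits lie in $M$ almost everywhere. In particular,*
$$u(x)=\frac1{2\pi}\int_0^{2\pi}\phi(\gamma(e^{i\theta}))\,d\theta .$$

**Proof:** The function $u$ is continuous on $\overline D$, and it is $C^{1,1}$ in $D$ by [Kr] (for the ball, by [BT]). Let $x$ be a point of rank $p$. On the leaf of Theorem 1, and on the disc of Theorem 3, write $u=\operatorname{Re}h$ with $h$ analytic. Take $f=e^{i\alpha-h}$ with a suitable real constant $\alpha$. The last formula is the mean value property of the bounded harmonic function $u\circ\gamma$. $\square$

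**Note:** Theorem 1 may be applied in any open subset of $D$, with the largest rank occurring there on a set of positive measure. So every nonempty open subset of $N$ contains analytic discs.

We next remove the circular symmetry. A $C^{1,1}$ hypersurface is locally a graph, and its Levi form is defined wherever the gradient of the graphing function is differentiable. This is the case almost everywhere.

**Theorem 4.** *Let $\Sigma$ be a $C^{1,1}$ open piece of the boundary of a pseudoconvex domain $\Omega\subset\mathbb C^\ell$. Suppose that its Levi form has rank at most $p$ almost everywhere, where $0\le p\le\ell-2$. Then every point at which the Levi form is defined and has rank $p$ lies on a complex submanifold of $\Sigma$ of dimension $\ell-1-p$.*

**Proof:** Take the point to be $0$. Near it write $\Omega=\{\rho<0\}$, where
$$\rho=\operatorname{Re}z_\ell-F(z_1,\dots,z_{\ell-1},\operatorname{Im}z_\ell),\qquad dF(0)=0.$$
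Let $d(z)$ be the distance from $z$ to $\partial\Omega$ in the complex line parallel to the $z_\ell$-axis. By pseudoconvexity, $u=-\log d$ is plurisubharmonic.

Put $n=\rho_{\bar z_\ell}/|\rho_{z_\ell}|$. The map $(q,t)\mapsto q-t\,n(q)e_\ell$ from $\Sigma\times\mathbb R$ to $\mathbb C^\ell$ is bi-Lipschitz near $(0,0)$, since in graph coordinates it is a small Lipschitz perturbation of a linear isomorphism. Hence for $z\in\Omega$ near $0$, the distance $d(z)$ is attained at a unique point $\pi(z)\in\Sigma$. The map $\pi$ is Lipschitz, and it is differentiable at $z$ whenever the Levi form is defined at $\pi(z)$.

Differentiating a minimum which is attained at a unique point, we obtain
$$u_{z_\ell}=\frac1{2(\pi_\ell-z_\ell)},\qquad u_{z_j}=u_{z_\ell}\cdot\frac{\rho_{z_j}}{\rho_{z_\ell}}\circ\pi .\tag{16}$$
In particular $u$ is locally $C^{1,1}$.

Suppose that the Levi form is defined at $\pi(z)$. The restriction of $d\pi$ to the $z_\ell$-direction has real rank one, so $\partial\pi_\ell/\partial\bar z_\ell\ne0$. The $(1,0)$ vectors $X$ with $\bar X\pi_\ell=0$ therefore form a hyperplane $V$ which does not contain $\partial/\partial z_\ell$. Since $\pi_j=z_j$ for $j<\ell$, the map $\pi_*$ takes $V$ isomorphically onto the $(1,0)$ tangent space of $\Sigma$.

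A vector $X$ is null for $dd^cu$ when $\bar Xu_{z_j}=0$ for all $j$. By (16), this means that $X\in V$ and that $\overline{\pi_*X}$ annihilates each $\rho_{z_j}/\rho_{z_\ell}$. The latter condition says that $\pi_*X$ is a Levi null vector of $\Sigma$. So the two null spaces have the same dimension.

Thus $u$ satisfies (3), with $p+1$ in place of $p$, on the part of $\Omega$ near $0$. Each point $x$ there with $\pi(x)=0$ has rank $p+1$. Theorem 1 gives a leaf $\Gamma_x$ of dimension $\ell-1-p$ on which $u_{z_\ell}$ is analytic. By (16), $\pi$ is analytic on $\Gamma_x$. It is an immersion at $x$, because the tangent space of $\Gamma_x$ lies in $V$. The image of a neighborhood of $x$ in $\Gamma_x$ is the required submanifold. $\square$

**Corollary 3.** *Let $X\subset\mathbb C^\ell$ be any compact set. Suppose that, in a ball disjoint from $X$, the hull $\widehat X$ is the closure of one side of a $C^{1,1}$ hypersurface $\Sigma$. Then in every nonempty open subset of $\Sigma$, the analytic discs contained in $\Sigma$ cover a set of positive surface measure.*

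**Proof:** The interior of $\widehat X$ is pseudoconvex. If the Levi form of $\Sigma$ were positive definite at a point, the Levi polynomial would give a local peak function for $\widehat X$ there. This is excluded by Rossi's local maximum principle [Ro]. So the rank is at most $\ell-2$ wherever it is defined. In the given open subset, apply Theorem 4 with the largest rank that occurs on a set of positive measure. $\square$

**Corollary 4.** *Let $(X,\omega)$ be a compact Kähler manifold of dimension $n$. Let $\Phi$ be the weak geodesic joining two smooth Kähler potentials, regarded as a function on the product of $X$ and an annulus, and put $\Omega=\omega+dd^c\Phi$. Then $\Omega^n$ is an integral of pairwise disjoint complex curves on which $\Omega$ vanishes.*

*Through almost every point at which $\Omega$ is positive definite in the $X$-directions there passes a unique germ of such a curve, and it is a graph over an open subset of the annulus.*

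**Proof:** By [Ch], $\Omega$ is nonnegative, has bounded coefficients, and satisfies $\Omega^{n+1}=0$. Apply Theorem 1 and the proof of Theorem 2 to its local potentials, with $p=n$. $\square$

**Note:** For smooth solutions these curves form the foliation studied by Donaldson [Do]. Ross and Witt Nyström [RW] showed that, for the Dirichlet problem over a disc, an open set may meet no *proper* harmonic disc. The present results show that local leaves nevertheless exist.

We close with two examples. The first shows that the rank hypothesis in Theorem 1 cannot be omitted, even on a set of positive volume and with smooth boundary data.

**Example 1.** Let $B$ be the unit ball in $\mathbb C^2$. By [DL] there is a compact set $X\subset\partial B$ whose hull has positive volume and contains no analytic disc. Following a well known construction, let $\phi\ge0$ be a $C^\infty$ function on $\partial B$ which vanishes exactly on $X$, and let $u\ge0$ be the corresponding solution.

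By the maximum principle, $u=0$ on $\widehat X$. If $z\notin\widehat X$, there is a polynomial $P$ with $\operatorname{Re}P<0$ on $X$ and $\operatorname{Re}P(z)>0$. Then $\varepsilon\operatorname{Re}P\le\phi$ for small $\varepsilon>0$, so $u(z)>0$.

A harmonic disc centered in $\widehat X$ must therefore lie in $\{u=0\}=\widehat X$, and so it is constant. $\square$

The second example shows that the discs in Theorem 3 cannot always be made proper.

**Example 2.** Let $\alpha>1$ be irrational, and let $u=|z_1|^2|z_2|^{2\alpha}$ on $B$. Then $u$ is $C^2$ and satisfies (3) with $p=1$. Each point $(a,b)$ with $ab\ne0$ has rank $1$. Its leaf is parametrized by $\zeta\mapsto(ae^{\alpha\zeta},be^{-\zeta})$ on a vertical strip, and is dense in a real hypersurface.

The image of a proper harmonic disc through $(a,b)$ would be a closed analytic curve in $B$. By Theorem 1 and analytic continuation it would contain this leaf, which is impossible. $\square$
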